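# Efficient Simulation of Graph States Excluding a Vertex-Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph state is a quantum state with one qubit for each vertex of a graph. Geelen conjectured that, on every proper vertex-minor-closed class of graphs, measurements of graph states can be simulated classically in polynomial time. This was known for circle graphs and for graphs of bounded rank-width. We prove the conjecture. The algorithm inserts one vertex at a time and rests on a single polynomial identity that holds throughout the class. We establish that identity by growing a chord diagram inside the graph.

## 1 Introduction

*Local complementation* at a vertex complements the subgraph induced on its neighbours. A *vertex-minor* of a graph is obtained by local complementations and vertex deletions. Circle graphs, the intersection graphs of chord diagrams, are closed under both operations, and Bouchet used this to recognize them [1]. Gioan, Paul, Tedder and Corneil [8] reduced the recognition time to almost linear, and Paul and Rutter [17] to linear. The introduction of [8] recalls a wider expectation, that circle graphs play for vertex-minors the part that planar graphs play for minors. Geelen, Kwon, McCarty and Wollan [7] have since proved the corresponding grid theorem.

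A central algorithmic conjecture of this theory concerns the *graph state*
$$|G\rangle=2^{-n/2}\sum_{S\subseteq V(G)}(-1)^{e(S)}|S\rangle ,$$
where $n=|V(G)|$ and $e(S)$ counts the edges inside $S$. A *measurement-based computation* measures the qubits one at a time, choosing each qubit and basis from the earlier results. On grids, this is as powerful as quantum circuits [18]. Geelen's *simulation conjecture* (see [13]) states that excluding any vertex-minor makes the model classically simulable.

Van den Nest, Dür, Vidal and Briegel [21] gave a simulation for bounded rank-width. By [7], this covers the exclusion of a circle graph. Planar code states were treated in [5, 4], and circle graphs by Harrison et al. [10]; see also Hahn et al. [9]. Each of these algorithms uses a decomposition or a drawing of its input. The closest structural work is McCarty's local structure theorem [13], which describes how single vertices attach to a large circle graph.

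Call a graph *$H$-free* if it has no vertex-minor isomorphic to $H$.

**Theorem 1.1.** *For every graph $H$ there are randomized classical algorithms that, given an $H$-free graph $G$ and $\varepsilon>0$,*

1. *compute the inner product of $|G\rangle$ with a given product vector exactly, failing with probability at most $\varepsilon$;*
2. *sample the results of any measurement-based computation on $|G\rangle$, within total variation distance $\varepsilon$.*

*Vectors and bases are given over $\mathbb Q(i)$. The running time is polynomial in the input size and $\log(1/\varepsilon)$.*

The key notion is the following. For $R\subseteq V(G)$, an *output* on $R$ is a vector obtained from $|G\rangle$ by applying an arbitrary complex covector to each qubit outside $R$. The set $R$ is *universal* if its outputs are dense in $(\mathbb C^2)^{\otimes R}$.

**Theorem 1.2.** *For every graph $H$ there is an integer $c$ such that no $H$-free graph has a universal set of size $c$.*

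To prove this, we represent circle graphs by 4-regular graphs and record any departure from a circle graph by a self-dual code (Section 2). Routing lemmas allow such a code to be wired arbitrarily (Section 3). We choose an extremal code, insert chords for as long as possible, and obtain a quadratic equation that rules out universality (Section 4). Theorem 1.2 then lets us compute high derivatives of the amplitude from low ones, which gives the algorithm (Section 5). The algorithm needs no decomposition of $G$.

Several ideas are borrowed. Describing vertices by edge sets of a 4-regular graph follows [13]. Twin moves, and the reduction opening Lemma 4.8, come from the Disentangling Lemma of [7]. Lemma 4.1 adapts an argument of Oum [16]. Differentiating a minimal equation is a device of Draisma and Kuttler [6]. Interpolation along a random line is as in Lipton [12], and the passage from amplitudes to samples is due to Bravyi, Gosset and Liu [4].

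## 2 Preliminaries

### 2.1 Basic Definitions and Terminology

Sets are identified with vectors over $\mathbb F_2$. We write $G*v$ for local complementation and $G\wedge uv=G*u*v*u$ for the pivot on an edge $uv$. The three *removals* of $v$ are $G-v$, $(G*v)-v$ and $(G\wedge uv)-v$; they all mean $G-v$ if $v$ is isolated.

The *cut-rank* $\rho(X)$ is the binary rank of the adjacency matrix between $X$ and its complement. It is symmetric and submodular. Let $\kappa(S,T)$ be the least $\rho(X)$ with $S\subseteq X\subseteq V(G)\setminus T$. A set $R$ is *well-linked* if $\rho(X)\ge\min(|R\cap X|,|R\setminus X|)$ for all $X$. The rank-width is then at least $|R|/3$.

**Theorem 2.1** ([7]). *Each circle graph is a vertex-minor of every graph of sufficiently large rank-width.*

**Lemma 2.2** ([16]; see also [7, Section 4]).

(a) *If $v\notin S\cup T$, at least two of the three removals of $v$ preserve $\kappa(S,T)$.*

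(b) *If $v\notin A\cup A'$, then $\rho_G(A\cap A')+\rho_G(A\cup A'\cup\{v\})\le\rho_{G-v}(A)+\rho_{(G*v)-v}(A')+1$.*

Let $u,u'$ lie outside a set $P$ and have the same neighbours in $P$. The *twin move* replaces $G$ by $G*u*u'$ if they are non-adjacent, and by $G\wedge uu'$ otherwise. Write $u(a)$ for the adjacency of $u$ and $a$. The adjacency of two other vertices $a,b$ changes, respectively, by
$$u(a)u(b)+u'(a)u'(b)\qquad\text{or}\qquad u(a)u'(b)+u'(a)u(b).\tag{1}$$
A vertex *distinguishes* $u,u'$ if it is adjacent to exactly one of them. The move adds $N(u)\cap P$ to the neighbourhood in $P$ of each such vertex, and changes no other neighbourhood in $P$. Deleting $u$ before or after the move gives two different removals, up to local complementation.

### 2.2 Systems

We extend Bouchet's isotropic systems slightly. A *qubit* $v$ carries the plane $\{0,\mathsf X_v,\mathsf Y_v,\mathsf Z_v\}$ over $\mathbb F_2$, with its symplectic form. A *leg* carries $\mathbb F_2$, with multiplication. A *system* is a subspace $L=L^\perp$ of an orthogonal sum of such spaces.

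A *code* is a system without qubits, that is, a binary self-dual code. A *matching* is a code spanned by disjoint pairs of legs. A word *splits* a pair if it contains exactly one of its legs. The *distance* between systems $L,L'$ is $\dim L-\dim(L\cap L')$.

To *measure* a qubit, choose one of its three letters, keep the vectors orthogonal to that letter, and erase the qubit. To *join* two legs, keep the vectors that agree on them, and erase both. These operations produce systems, commute, and do not increase distance. An *outcome* is a code obtained by measuring all qubits.

A measurement of several qubits is *regular* if $L$ meets the span of the chosen letters only in $0$. Any measurement can be made regular without changing its result. Indeed, if a vector of that intersection involves $v$, changing the letter at $v$ preserves the result and shrinks the intersection.

The system of a graph is spanned by the vectors $\mathsf X_v+\sum_{w\in N(v)}\mathsf Z_w$. Up to renaming letters, every system without legs has such a *graph form*, in which a given regular measurement uses only the letters $\mathsf Z$. The three measurements of a qubit are its three removals [2], with $\mathsf Z$ being deletion. Moreover,
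$$\rho(X)=|X|-\dim\{x\in L: x\text{ is supported on }X\}.$$

We use this formula for sets of qubits in any system, and put $\kappa(S)=\min_{X\supseteq S}\rho(X)$. This is a matroid rank function. The even sets of legs, modulo the set of all legs, form a symplectic space and may be regarded as further qubits. Hence Lemma 2.2(a) applies to $\kappa(S)$.

**Remark 2.3.** The three outcomes of a one-qubit system are either equal or distinct. If they are distinct and one is $C$, the others are $(C\cap y^\perp)+\langle y\rangle$, with $y$ in a fixed coset of $C$. Two matchings at distance one differ on just four legs. So if two of the three outcomes are matchings, then so is the third.

**Remark 2.4.** On a code, the trilinear form $|x\cap y\cap z|\bmod 2$ is alternating. It vanishes exactly when the code is closed under intersection, that is, when the code is a matching.

### 2.3 Networks

A *network* is a multigraph whose vertices, called *nodes*, have degree four, apart from at most one distinguished vertex of even degree, the *hub*. Edges not incident with the hub are *ordinary*. The *order* of a vertex set $X$ is the size of its cut $\delta(X)$.

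Regard a node as a system with four legs and one qubit. The plane of the qubit consists of the even sets of these legs modulo complementation, and the system pairs each even set with its class. Place a code $C$ at the hub of a network $F$ and join legs along the edges. The result is denoted $L(F,C)$. Its vectors are the images of the *flows*, the edge sets that are even at each node and meet the hub in a word of $C$. Without a hub, it is the system of a circle graph [2].

Measuring a node *splits* it: its edges are concatenated in pairs. Splittings create no closed trails unless we say otherwise. A network *extends* a 4-regular graph $A$ if it can be split to $A$, the hub being split too. The trails that become edges of $A$ are *arcs*. A *routing* of $X$ splits all nodes of $X$, but not the hub.

Suppose now that the hub has no loops and that deleting it leaves $F$ connected. Then only the flows $\emptyset$ and $E(F)$ have image zero. Let $L$ have further qubits $W$ whose $\mathsf Z$-measurement is regular and gives $L(F,C)$. Each vector of $L(F,C)$ lifts uniquely to a vector of $L$ with only letters $\mathsf Z$ on $W$. The coefficient of $\mathsf Z_w$ is a linear functional, the *label* of $w$. In graph form, it is the neighbourhood of $w$ among the nodes.

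On flows, the label equals $x\mapsto|x\cap y_w|$ for an even edge set $y_w$, called a *representative*. It is unique up to adding cuts and words of $C$.

**Lemma 2.5.** *Fix representatives $y_w$, and let $\tilde y_w$ contain one half of each edge of $y_w$. For some matrix $J$, the system $L$ is obtained by attaching the nodes and the hub to the* edge system *spanned by*
$$e+\sum_{w:\,e\in y_w}\mathsf Z_w\quad(e\in E(F)),\qquad \tilde y_w+\mathsf X_w+\sum_{w'}J_{ww'}\mathsf Z_{w'}\quad(w\in W),$$
*whose legs are the half-edges of $F$.*

*Proof.* Any $J$ with $J_{ww'}+J_{w'w}=\langle\tilde y_w,\tilde y_{w'}\rangle$ gives a system. After attachment, its $\mathsf Z$-measurement is regular, with result $L(F,C)$ and the prescribed labels. In graph form it can therefore differ from $L$ only within $W$. Adding a symmetric matrix to $J$ corrects this. ∎

Splitting nodes gives an edge system of the new network, in which a trail belongs to $y_w$ when it meets the old $y_w$ oddly.

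Suppose that every edge of every $y_w$ meets a vertex set $X$. The *gadget* of $X$ is the part of the edge system on the edges meeting $X$, with the vertices of $X$ attached. Its legs are the outer halves of $\delta(X)$.

To *pinch* edges is to subdivide each once and identify the new vertices.

**Remark 2.6.** Suppose that $y_w$ consists of two edges, and pinch them into a node $w$ to obtain $F'$. Then the system on the nodes and $w$ is $L(F',C)$, because a graph is determined by deleting one vertex and giving its neighbourhood. This is the insertion of a chord.

### 2.4 States

We use standard facts about stabilizer states [11]. A system without legs determines a state up to Pauli operators. Renaming letters applies single-qubit unitaries. Applying an eigen-covector of a letter gives zero or a state of the measured system.

For $X\subseteq V(G)$, the state $|G\rangle$ is a sum of $2^{\rho(X)}$ tensor products. In each, the factor outside $X$ is $|G-X\rangle$ multiplied by Pauli operators. In particular, universal sets are well-linked. Subsets of universal sets are universal.

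To $2m$ legs we associate anticommuting operators $\gamma_1,\dots,\gamma_{2m}$ on the exterior algebra of $\mathbb C^m$. Their even products are the Pauli operators of its even part. A matching has a basis of common eigenvectors, indexed by strings in $\{0,1\}^m$ of one parity. Put
$$\beta(\varphi,\psi)=\sum_i(\gamma_i\varphi\otimes\gamma_i\psi+\gamma_i\psi\otimes\gamma_i\varphi).$$
The first assertion below is the usual equation of fermionic Gaussian states [3].

**Lemma 2.7.** *Let $\varphi$ be a basis vector of a matching. Then $\beta(\varphi,\varphi)=0$. If $\beta(\varphi,\psi)=0$, then $\psi$ involves only basis vectors within Hamming distance two of $\varphi$.*

*Proof.* Choose creation and annihilation operators $a_j^\dagger,a_j$ for the pairs so that $a_j\varphi=0$. Up to a scalar,
$$\beta(\varphi,\psi)=\sum_j(a_j^\dagger\varphi\otimes a_j\psi+a_j\psi\otimes a_j^\dagger\varphi).$$
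This is zero for $\psi=\varphi$. Whenever it is zero, each $a_j\psi$ lies in the span of the vectors $a_i^\dagger\varphi$. ∎

## 3 Routing in Networks

### 3.1 Frames

**Definition 3.1.** For $K\ge100$, a *$K$-frame* is a connected 4-regular graph with at least $9^K$ nodes and a complete minor of order $4K$, in which every cut of at most $K$ edges has a side inducing a forest.

Arbitrarily large $K$-frames exist. Take 4-regular expanders of large girth [15]; large girth forces the minor [20].

Let $F$ extend a $K$-frame $A$. A set is *small* if it has order at most $K$ and its nodes in $A$ induce a forest of $A$. A small set is *free* if no small superset has lower order. We call $F$ *tree-like* if every small set induces a forest of $F$.

Hubs in this section have degree at least four, so a forest of order $k$ has at most $k/2$ vertices. Hence unions and intersections of two small sets are small whenever their order is at most $K$. In a tree-like network the hub is free, has no loops, and its deletion leaves a connected graph.

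**Lemma 3.2.** *Pinching edges at pairwise distance more than $K$ keeps a network tree-like. So does pinching them into the hub, if they are also at distance more than $K$ from it.*

*Proof.* The old vertices of a new small set form an old small set, hence a forest with at most $K/2$ vertices. A cycle in the new set would give a cycle in this forest, or a path in it between two of the distant places. ∎

### 3.2 Wiring Property

The *closure* of a free set $X$ of order $k\le K/2$ is the union of its small supersets of order $k$. By submodularity, it is small and has order $k$.

**Lemma 3.3.** *Let $w\notin V(A)$ be a node outside the closure of $X$. Splitting $w$ along the arcs keeps $X$ free.*

*Proof.* Otherwise some small $X'\supseteq X$ has order at most $k-2$ afterwards. Restore $w$ on the better side of this cut. The order grows only if one new edge lay inside $X'$ and the other outside. In that case $X'\cup\{w\}$ has order at most $k$, which puts $w$ in the closure. ∎

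We use a theorem of Robertson and Seymour [19, Section 5]. Suppose a graph has a set $T$ of $2p$ vertices and a model of a complete minor of order at least $3p$. Suppose that no set of fewer than $2p$ vertices separates $T$ from a branch set that it avoids. Then every pairing of $T$ is realized by disjoint paths.

**Lemma 3.4.** *Let $F$ extend a $K$-frame $A$. Let $X$ be a free set of order $k$, containing the hub if there is one. Let $E_0$ be a set of edges of $A$ at pairwise distance more than $K$, and suppose $k^*=8(3k+|E_0|)\le K/2$. Then $F$ can be split along arcs, outside $X$, to a network $F_1$ with a set $X^*\supseteq X$ of order at most $k^*$ such that:*

(a) *every edge with no end in $X^*$ is an entire arc not in $E_0$;*

(b) *some routing of $X^*\setminus X$ continues each edge of $\delta(X)$ to an edge of $\delta(X^*)$; all but $3k$ members of $E_0$ lie on distinct trails of it that avoid $X$ and otherwise consist of entire arcs not in $E_0$;*

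(c) *with $X^*$ contracted to a hub, $F_1$ can be split to any network having the same legs at its hub and at most $K/8$ nodes, if closed trails are discarded.*

*Proof.* Apply Lemma 3.3 until all vertices outside $V(A)$ lie in the closure $\bar X$. At most $2k$ arcs have an end in $\bar X$, and at most $k$ others meet it. Call these arcs *touched*. Let $X_1$ be a small set of $A$, of least order, containing the ends of the touched arcs and of $E_0$. Then $X^*=X_1\cup\bar X$ has order at most $k^*$ and satisfies (a).

Since $X$ is free, Menger's theorem gives $k$ edge-disjoint paths from $\delta(X)$ to $\delta(X^*)$. Decompose the remaining edges into trails, and splice closed trails into others. At most $3k$ components of the forest $A[X_1]$ contain a touched arc, and each component contains at most one edge of $E_0$. This proves (b).

For (c), add to $X_1$ the required number of nodes of $A$, at distance more than $K$ from each other and from $X_1$. Components of small sets are short trees, so the resulting set $X_2$ is free. We must realize a prescribed pairing of $\delta(X_2)$ by edge-disjoint trails outside $X_2$.

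The complete minor gives $4K$ edge-disjoint connected subgraphs, each with an edge, that pairwise share a node. At least $2K$ of them avoid $X_2$. They form a complete minor in the line graph of the edges not inside $X_2$, where edges are adjacent if they share a node outside $X_2$.

Suppose that fewer than $|\delta(X_2)|$ edges separate $\delta(X_2)$ from one of these subgraphs. Then some $X'\supseteq X_2$ of lower order misses at least $K$ of them. Five of them cannot lie in a forest, since pairwise intersecting subtrees have a common node and degrees are four. So $X'$ is small, contradicting freeness. The theorem of Robertson and Seymour now gives the trails. ∎

Taking $X=E_0=\emptyset$ and splicing closed trails, we see that a $K$-frame extends every connected 4-regular graph with at most $K/8$ nodes.

### 3.3 Parity Properties

Two edge sets are *equivalent* if they differ by a cut. Given an edge set $y$, a trail is *odd* if it meets $y$ oddly.

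**Lemma 3.5.** *Let $X$ induce a forest, and let all edges of $y$ meet $X$. After adding cuts of nodes of $X$ to $y$, there is a routing of $X$ in which each trail has at most one edge of $y$. On a trail from the hub, this can only be the edge at the hub.*

*Proof.* Some node of $X$ has three edges leaving $X$. By adding its cut, arrange that at most one of the three is in $y$. Split the node so that its fourth edge is paired with one of the three that is not in $y$. Repeat on the smaller forest. ∎

The next statement follows from McCarty's min-max theorem.

**Theorem 3.6** ([14]). *Let $o$ be a vertex of a connected Eulerian multigraph, and let $y$ be an edge set. Suppose that every partition of the edges into closed trails, each visiting $o$ once, has fewer than $j$ odd trails. Then there are $y'$ equivalent to $y$ and a set $S\ni o$ with*
$$|y'\cap E(S)|+\sum_Y\left(\tfrac12|\delta(Y)|-1\right)<j,$$
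*where $E(S)$ is the set of edges inside $S$ and $Y$ ranges over the components left by deleting $S$.*

**Lemma 3.7.** *Let $\ell\ge4$, $k=5\ell+4N+16$ and $K'\ge100k$. For large $K$, let $F$ be a tree-like extension of a $K$-frame, with a hub of degree $\ell$, and let $y$ be an even edge set. Say that a set* covers *$y$ if it contains the hub and meets all edges of some set equivalent to $y$. Then one of the following holds.*

(a) *A free set of order at most $k$ covers $y$.*

(b) *$F$ can be split at nodes to an extension of a $K'$-frame in which a free set $X$ of order at most $k$ covers $y$. Moreover, some routing of $X$ continues every hub edge to $\delta(X)$ and has at least $N$ odd trails avoiding the hub.*

*Proof.* Consider the 4-regular graph formed by a closed walk through a large square array, first row by row and then column by column. Our network extends it. Colour each node by the parity of $y$ between its two visits, and split along the walk to a large monochromatic subarray. These parities determine an even edge set up to equivalence, so $y$ is now equivalent to a set of at most two edges.

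The remaining graph contains a large grid. By an orthogonal drawing, with unused closed trails spliced in, it extends a fixed $K'$-frame $A'$. Thus $F$ extends $A'$, and we may assume that at most two arcs are odd. Smallness now refers to $A'$. In $F$, this changes nothing for orders at most $K'$.

Let the *weight* be the least order of a small set covering $y$. Assume that (a) fails, so the weight exceeds $k$. Split nodes along arcs, keeping the hub free by Lemma 3.3. After each splitting, also split all nodes in small sets of order two; this lowers no other order.

Each such set contains one of the two new edges. By submodularity, these sets lie in at most two sets of order two. So the nodes removed in one step form a set of order at most eight, and the weight falls by at most eight. When the process stops, the closure of the hub and two further nodes cover $y$, so the weight is at most $\ell+8$. At some time it therefore lies in $(k-8,k]$. Let $X$ attain it. Then $X$ is free, and we may assume that all edges of $y$ meet $X$.

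Keep the edges meeting $X$, and identify the hub and all vertices outside $X$ to a vertex $o$. Suppose that no routing has $\ell+N$ odd trails, and apply Theorem 3.6. Each component $Y$ has order at least four. The hub, these components, and one end of each edge of $y'\cap E(S)$ then cover $y$ with order at most $\ell+4(\ell+N)<k-8$. This is a contradiction.

By Menger's theorem, another routing continues every hub edge to $\delta(X)$. That is, it has $\ell$ odd trails for the set of hub edges.

It remains to see that one routing can be optimal for two edge sets. At any node of an optimal routing, one of the other two splittings is also optimal. If one trail visits the node twice, reverse the part between the visits. If two odd trails meet there, one of the two exchanges keeps both odd. In the other cases no exchange loses an odd trail. So each edge set allows two of the three splittings. Choose a common one and continue by induction. ∎

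## 4 Available Codes and Incremental Chord Insertion

This section proves Theorem 1.2. Suppose that $H$-free graphs have arbitrarily large universal sets.

A system on a set $B$ of qubits is *realizable* if it is obtained by measurement from an $H$-free graph $G$ having a universal set $R$ with
$$|X\cap B|\le4^{\rho_G(X)+1}\qquad\text{for all }X\subseteq V(G)\setminus R.\tag{2}$$
Measurement preserves realizability. A code $C$ is *available* if $L(F,C)$ is realizable for every network $F$ with the appropriate hub. Joining legs and adding pairs preserve availability.

### 4.1 Distance Property

**Lemma 4.1.** *Every matching is available.*

*Proof.* Take a large universal set $R$, and a minimal vertex-minor in which $R$ is well-linked. By Theorem 2.1, it contains any given circle graph. So it suffices to show in this minor that a set $X$ disjoint from $R$, with $\rho(X)=k$, has size at most $(4^{k+1}-1)/3$. We use induction on $k$.

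Let $v\in X$ and $X'=X-v$, and let $\rho'$ be the cut-rank after a removal of $v$. We claim that $X'$ is the union of two sets with $\rho'<k$. This is clear if $\rho'(X')<k$. Otherwise the removal does not change the vectors supported outside $X$, so it preserves the cut-rank of all sets outside $X$. By minimality, some set $Y$ violates well-linkedness after the removal, while $Y\cup X'$ and $Y\setminus X'$ do not. Submodularity gives $\rho'(X'\cap Y)<k$ and $\rho'(X'\setminus Y)<k$, as claimed. In particular $k>0$.

Apply the claim to the two removals in Lemma 2.2(b). We get sets $A,A'$ with $|A\cap A'|\ge(|X|-1)/4$ such that $A\cap A'$ or $A\cup A'\cup\{v\}$ has cut-rank less than $k$. Induction finishes the proof. ∎

**Lemma 4.2.** *There is $d$ such that every available code is within distance $d$ of a matching.*

*Proof.* Let $M$ be a matching nearest to an available code $C$, and suppose that their distance $p$ is large. Let $\sigma(c)$ be the set of pairs split by $c$. Then $Y=\sigma(C)$ has dimension $p$ and consists of even sets, and $C\cap M=Y^\perp$. Choose words $c_1,\dots,c_p$ and pairs $f_1,\dots,f_p$ with $f_j\in\sigma(c_i)$ exactly when $i=j$. Put $b_i=\sigma(c_i)-f_i$.

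We have $b_i\ne b_j$ for $i\ne j$. Otherwise, re-pairing the legs of $f_i\cup f_j$ gives a matching containing $C\cap M$ and $c_i+c_j$. By Ramsey's theorem, we may keep many indices so that $|b_i+b_j|$ is always two or always at least four.

*The first case.* Here $b_i=b+\{g_i\}$ for distinct pairs $g_i$. The word $c_i+c_j$ respects exactly one of the two re-pairings of $f_i\cup g_i$. By Ramsey's theorem, we may assume that for each $i$ this re-pairing depends only on whether $j>i$. Then $c_1+c_2$ is constant on $f_3\cup g_3$ and on $f_4\cup g_4$, and symmetrically for $c_3+c_4$. We can therefore re-pair these four groups to get a matching containing both words. For $x\in C\cap M$, the sum $x(f_i)+x(g_i)$ is independent of $i$, so at most one dimension of $C\cap M$ is lost. The new matching is nearer, a contradiction.

*The second case.* We use two operations on $C$ and $M$. *Closing* a pair joins its legs, and keeps the members of $Y$ that avoid it. *Chaining* two pairs $e,e'$ joins a leg of each. If $\{e,e'\}\notin Y$, this just adds the two coordinates of $Y$, because some word of $C\cap M$ contains exactly one of $e,e'$.

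Choose two indices, let $d_1$ be the sum of their sets $b_i$, and choose an ordered set $S_1$ of four members of $d_1$. Keep a sixteenth of the other indices, agreeing on $S_1$, and repeat. Thus $d_j$ avoids $S_i$ for $j>i$. By Ramsey's theorem, we may assume that $d_i$ has the same pattern on $S_j$ for all $i<j$.

Close the unused pairs $f_i$. For each $d_j$, chain its two pairs $f_i$ and close the result. The $d_j$ now form a basis of $Y$. If the common pattern is nonzero, close one of its positions in each $S_{2j}$, which leaves the basis $d_{2j-1}+d_{2j}$. In either case, each basis element has four pairs that lie in no other. Chain all remaining pairs and close them; by parity, this loses nothing.

We now have many groups of four pairs, each split by one basis word. The parity of the number of pairs of group $j$ contained in word $i$ is symmetric in $i,j$, by orthogonality. By Ramsey's theorem and closing unwanted groups, make it constant. If it is odd, combine the groups two at a time: chain a pair from each and close it, then chain three of the six remaining pairs. In either case we obtain a direct sum of many copies of
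$$\{(x_1,x_1',\dots,x_4,x_4'):\ x_1+x_1'=\dots=x_4+x_4',\ \ x_1+\dots+x_4=0\}.$$

Use one copy for each edge of $H$, and form a closed walk as follows. For each vertex $u$ of $H$ in turn, pass through one pair of each copy at $u$, then through a node $u$, then through a second pair of each of those copies in reverse order, and then through $u$ again. In each copy, let exactly one unprimed leg face the visit that its pair encloses. All these pairs belong to the hub.

In a flow, let $\xi_{uv}$ be the change across the pairs of the copy $uv$, and let $\eta_u$ be the change at each visit to $u$. The code imposes $\xi_{uv}=\eta_u+\eta_v$. The image of the flow at $u$ has coordinates $\eta_u$ and
$$\sum_{v\in N(u)}\xi_{uv}=\deg(u)\eta_u+\sum_{v\in N(u)}\eta_v.$$
This is the system of $H$ up to renaming letters, a contradiction. ∎

### 4.2 An Extremal Code

Every code is uniquely a sum $C_0\oplus M$, where $M$ is a matching and $C_0$ has no word of weight two. Its *defect* is the length of $C_0$.

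**Definition 4.3.** A code $C$ has *type* $(r,\nu,N)$ if it is at distance $r$ from a code $C^-=C_0\oplus M$ of defect $\nu$, and every word of $C\setminus C^-$ splits at least $N$ pairs of $M$.

**Lemma 4.4.** *There are $r,\nu$ and $N_0\ge4$ such that:*

(a) *for every $N$, some available code has type $(r,\nu,N)$;*

(b) *no available code has type $(r+1,\nu',N_0)$, for any $\nu'$;*

(c) *no available code has type $(r,\nu',N_0)$ with $\nu'>\nu$.*

*Proof.* Call $r$ attainable if, for every $N$, some available code has a type $(r,\cdot,N)$. Zero is attainable by Lemma 4.1.

Let $C$ have such a type, and let $M'$ be a matching within distance $d$ of $C$. The words of $M$ that lie in $M'$ have codimension at most $r+d$ in $M$. So all but $2(r+d)$ pairs of $M$ are pairs of $M'$. If $r>d$, some word of $C\cap M'$ lies outside $C^-$, and hence $N\le2(r+d)$. There is therefore a largest attainable $r$, and (b) holds with some threshold $N_1\ge1$.

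Suppose that an available $C$ has type $(r,\nu',N_1)$ with $\nu'\ge2^{r+d+1}N_1$. The code $C_0$ is within distance $r+d$ of a matching. So at least $N_1$ pairs of that matching lie in one coset $e+C_0$, where $e\notin C_0$. They all belong to $C'=(C^-\cap e^\perp)+\langle e\rangle$.

Words of $C\setminus C^-$ split pairs of $M$. Hence $e\notin C+C^-$, and $C\cap C'=C\cap C^-\cap e^\perp$ has codimension $r+1$ in $C$. Every word of $C\setminus C'$ splits $N_1$ pairs of $M$, or all the new pairs. This contradicts (b).

So for $N\ge N_1$, the largest defect in a type $(r,\cdot,N)$ of an available code is finite. It does not increase with $N$. Let $\nu$ be its eventual value. ∎

We now fix the remaining constants, in order.

- Choose $s\ge4$ with $2^s>m^2$, where $m=\nu/2+2s$.
- Choose $b$ so that, in a network with a hub of degree $2m$, any set of more than $b$ nodes contains $s$ nodes at distance more than $4m$ from each other and from the hub.
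- Put $k=\nu+4N_0+2^{b+6}$.
- Take an available code $C$ of type $(r,\nu,N_0+3k)$, with $C^-=C_0\oplus M$. By adding pairs, assume that its length $\ell$ is at least four.
- The codes constructed below have length bounded in terms of these constants, so there are finitely many. Choose $K'$ so that each is available as soon as its networks with at most $K'/8$ nodes are realizable, and so that the size conditions of Section 3 hold.
- Choose $K\ge K'$ as in Lemma 3.7, with $N=N_0$.

From now on, *bounded* means bounded in terms of these constants.

Let $A$ be a very large $K$-frame. Pinch $\ell/2$ edges at pairwise distance more than $K$ into a hub, obtaining $F_0$. Assign the legs so that each pair of $M$ comes from one pinched edge, and let $E_0$ be the set of these edges. Let $F_0^-$ be obtained by undoing the pinching of $E_0$, so that $L(F_0,C^-)=L(F_0^-,C_0)$. If $\nu=0$, it has no hub.

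Finally, let $G$ and $R$ realize $L(F_0,C)$, by a regular measurement of the other vertices.

### 4.3 Label Property

**Lemma 4.5.** *Each label on $L(F_0,C)$ has a representative whose image in $F_0^-$ has fewer than $N_0$ ordinary edges.*

*Proof.* Keep only the vertex $w$ in question, and apply Lemma 3.7 to $y_w$. In case (a), route $X$ by Lemma 3.5. In both cases, the routed gadget has the single qubit $w$. Its $\mathsf Z$-outcome is $C_1=C\oplus M_1$, where $M_1$ consists of the trails avoiding the hub. The label corresponds to a coset $y+C_1$, where $y$ splits exactly the odd trails of $M_1$.

Suppose that every word of this coset splits at least $N_0$ pairs of $M\oplus M_1$. For a suitable $y$ in the coset, another outcome is $C'=(C_1\cap y^\perp)+\langle y\rangle$. Put $C_1^-=C^-\oplus M_1$. Then $y\notin C_1+C_1^-$, and $C'\cap C_1^-=C_1\cap C_1^-\cap y^\perp$. So $C'$ has type $(r+1,\nu,N_0)$. By Lemma 3.4, its sum with some matching is available. This contradicts Lemma 4.4(b).

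Thus case (a) holds, and some word of the coset splits fewer than $N_0$ of those pairs. Add the corresponding word of $C$ to the representative given by Lemma 3.5. ∎

Form the edge system with these representatives. Choose a basis $c_1,\dots,c_r$ of $C$ modulo $C\cap C^-$, and new qubits $U=\{u_1,\dots,u_r\}$. At the hub, replace $C$ by the system spanned by
$$x+\sum_i\langle x,c_i\rangle\mathsf Z_{u_i}\quad(x\in C^-),\qquad c_i+\mathsf X_{u_i}\quad(1\le i\le r).$$
Measuring $U$ with the letters $\mathsf X$ gives back $C$, and hence the system of $G$. Measuring it with the letters $\mathsf Z$ gives $C^-$.

The new system therefore has a graph form $G^+$ whose subgraph on $V(A)$ has system $L(F_0^-,C_0)$. The label of $u_i$ is represented by hub edges together with the edges of $E_0$ split by $c_i$. Every other label has a representative with fewer than $N_0$ ordinary edges.

### 4.4 Chord Insertion

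We modify $G^+$ and a network $F$, starting from $F=F_0^-$. At each stage, $B$ is the set of nodes, $G^+[B]$ has system $L(F,C_0)$, and $W=V(G)\setminus B$. Two steps are allowed:

1. a twin move at two vertices of $W$ with the same neighbours in $B\cup U$;
2. the insertion, by Remark 2.6, of a vertex of $W$ represented by two edges at distance more than $K$.

By Lemma 3.2, $F$ remains a tree-like extension of $A$. The graph on $V(A)\cup U$ never changes. So we can always represent the labels of $U$ by sets that split to their initial representatives.

**Lemma 4.6.** *At any stage, let $X$ be a free set of order at most $k$, containing the hub if there is one. Let $W_0\subseteq W$ have representatives whose edges all meet $X$. After deleting $U$ and $W\setminus W_0$, every outcome of the gadget of $X$ has defect at most $\nu$.*

*Proof.* Take a regular measurement giving an outcome of defect $\nu'$. Keep $U$, delete $W\setminus W_0$, and apply Lemma 3.4 to $X$ and $E_0$. By part (a), all edges of the representatives meet $X^*$. In the gadget of $X^*$, use the routing of part (b) and the given measurement.

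We obtain a system $\Sigma$ with qubits $U$. Its $\mathsf Z$-outcome $C_1^-$ is the given outcome plus a matching. For all but $3k$ edges $e\in E_0$, it contains a vector
$$\hat e+\sum_i\langle e,c_i\rangle\mathsf Z_{u_i},\tag{3}$$
where the $\hat e$ are distinct pairs of that matching.

The $\mathsf Z$-measurement of $\Sigma$ is regular. Indeed, a vector of $\Sigma$ in the span of the $\mathsf Z_{u_i}$ comes from a vector that vanishes on all the trails. By regularity of the given measurement, that vector vanishes on the qubits of the gadget of $X$. It is then a flow inside a forest, so it is zero.

Hence, for each $\xi\in\mathbb F_2^r$, some vector of $\Sigma$ has $\mathsf X$-coordinates $\xi$. The $\mathsf Z$-parts of the vectors (3) span $\mathbb F_2^r$, so we can cancel its $\mathsf Z$-coordinates. This gives a word of the $\mathsf X$-outcome $C_1$. By orthogonality, any word arising from $\xi$ splits $\hat e$ exactly when $\sum\xi_ic_i$ splits $e$. For $\xi\ne0$ this happens at least $N_0$ times, and the words with $\xi=0$ lie in $C_1^-$.

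So $C_1$ has type $(r,\nu',N_0)$. It is available by part (c), because the $\mathsf X$-measurement of $U$ returns us to $G$. Lemma 4.4(c) gives $\nu'\le\nu$. ∎

Call a label *good* if it has a representative with at most two edges, or one with only hub edges.

**Lemma 4.7.** *At every stage, all labels of $W$ are good.*

*Proof.* We first show that a label with at most $N_0$ ordinary edges is good. Take a free set $X$ of order at most $\nu+4N_0$, containing the hub and an end of each such edge. Route it by Lemma 3.5, and suppose that $j$ odd trails avoid the hub.

If the label is not good, then $j\ge1$ and the coset of Remark 2.3 contains no word of weight two. In the other two outcomes, the only words of weight two are then the even trails avoiding the hub. Their defect is $\nu+2j$, contrary to Lemma 4.6.

This settles the initial stage. A twin move adds two good labels. An insertion changes a good representative by at most the two halves of a subdivided edge. Either step leaves at most four ordinary edges, so the lemma follows by induction. ∎

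Fix a stage with $B$ as large as possible. After any further twin moves, every label of $W$ is *local*: it is zero, or represented by hub edges, or represented by two edges at distance at most $K$.

**Lemma 4.8.** *For any bounded set $\mathcal Y$ of nonzero local labels, some $D\subseteq W$ of bounded cut-rank contains all vertices of $W$ with label in $\mathcal Y$.*

*Proof.* For a nonzero local label $y$, let $\mathcal A(y)$ be the set of local $y'$ for which $y''=y+y'$ is local. We first show that it is bounded.

Representatives of the three labels sum to a cut plus a word of $C_0$. This cut has at most $\nu+6$ edges, so it is a disjoint union of cuts of trees with at most $K/2$ vertices. Suppose that $y'\ne0$ is represented at distance more than $4K$ from $y$ and the hub. Then the representative of $y'$, or its sum with that of $y''$, is itself a cut. So $y'=0$ or $y=0$, a contradiction.

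A *class* is a maximal set of vertices of $W$ with the same neighbours in $B\cup U$. By a twin move, a vertex that distinguishes two members of a class with label $y\ne0$ has its label in $\mathcal A(y)$.

Let $S$ be the set of vertices with label in $\mathcal Y$. We must bound $\kappa(S,B\cup U)$. While two vertices of $W\setminus S$ have the same neighbours in $S\cup B\cup U$, delete one, before or after their twin move. By Lemma 2.2(a), we can preserve $\kappa$.

Let $W_1$ consist of the remaining vertices of $W\setminus S$ with label in $\bigcup_{y\in\mathcal Y}\mathcal A(y)$, and let $W_2$ consist of the others. The set $S\cup W_1$ meets boundedly many classes. No vertex of $W_2$ distinguishes two members of a class in $S$. Hence each label occurs boundedly often in $W_2$.

Consequently, if $\rho(S\cup W_1)$ is large, some class $Q\subseteq W_1$ has large rank to $W_2$. Its label must be zero, since otherwise only boundedly many vertices of $W_2$ would distinguish its members.

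Choose many members of $Q$ with distinct neighbourhoods in $W_2$. Their neighbourhoods in $S$ are distinct too. So two of them, $x$ and $x'$, give at least three adjacency patterns on some class in $S$. Two vertices $v,v'$ of that class then differ on both $x$ and $x'$. Let $w\in W_2$ distinguish $x,x'$, and make the twin move at $x,x'$. No label changes. By (1), $v$ and $v'$ are still in one class, and $w$ now distinguishes them. This is a contradiction. ∎

### 4.5 Matching Property

Pinch $2s$ edges of $F$ into the hub, creating it if $\nu=0$, with all distances more than $K$. The resulting network $F^*$ is tree-like, and its hub has degree $2m$.

Fix a local representative for each label. By Lemma 4.8, delete $U$ and a set $D\subseteq W$ of bounded cut-rank, so that all remaining representatives are at distance more than $K$ from the hub of $F^*$.

Let $L^*$ be the remaining edge system with only the nodes attached. It has $2m$ legs. Joining them to $C_0$ plus a matching gives the system of $G^+-D-U$.

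**Lemma 4.9.** *In $L^*$, also after deleting vertices of $W$, every set of qubits with $\rho<s$ contains at most $b$ nodes.*

*Proof.* Otherwise it contains a set $S$ of $s$ nodes at distance more than $4m$ from each other and from the hub. Together with the hub, they form a free set. Delete the rest of $W$. By Lemma 3.4, we can wire all $4s$ edges at $S$ to legs. In the resulting system $\rho(S)=s$, and measurement does not increase $\rho$. ∎

**Lemma 4.10.** *Every outcome of $L^*$ is a matching.*

*Proof.* Suppose not. Delete vertices of $W$ for as long as some outcome is not a matching, and let $W_0$ be the set that remains. We claim that $\kappa(W_0)\le3$.

Otherwise take a four-element set $S\subseteq W_0$ with $\kappa(S)=4$. At any other qubit, two measurements preserve $\kappa(S)$, by Lemma 2.2(a). Two preserve the existence of a non-matching outcome, by Remark 2.3. So we can measure all other qubits and keep both properties.

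Now $\rho(S)=4$, so the system projects onto the planes of $S$. On a non-matching outcome, the coefficients of the four measured letters are therefore independent functionals. The kernel of each lies in an outcome in which the corresponding vertex is deleted, and such an outcome is a matching. Thus the form of Remark 2.4 vanishes on four independent hyperplanes. An alternating trilinear form with this property is zero. This contradiction proves the claim.

So $W_0$ lies in a set with $\rho\le3$, which contains at most $b$ nodes by Lemma 4.9. Joining the legs does not increase $\rho$. Hence $W_0$ has at most $2^{b+3}$ distinct labels.

In $F$, let $X$ be a small set of least order containing the hub and an end of each edge of their representatives. It is free and has order at most $k$. By the choice of $D$, the hub is a component of $X$ on its own, and the other components avoid the newly pinched edges.

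The gadget of these other components has a non-matching outcome, since the rest of the system consists of nodes and edges. Together with $C_0$, this gives an outcome of defect more than $\nu$, contrary to Lemma 4.6. ∎

**Lemma 4.11.** *Let $R'$ be a set of $q$ qubits of $L^*$ whose subsets of size at most $s$ are independent for $\kappa$. Then the outputs of $G^+-D-U$ on $R'$ lie in a variety of dimension at most $2^m(q+1)^s$.*

*Proof.* Take a state of $L^*$. Apply a product covector $\theta$ outside $R'$, and $\langle0|+t_v\langle1|$ at each $v\in R'$. This leaves a vector $\varphi_\theta(t)$ on the legs, multilinear in $t$. The outputs are images of the polynomials $\varphi_\theta$ under a fixed linear map.

The expression $\beta(\varphi,\varphi)$ is quadratic in each single-qubit covector. By Lemmas 4.10 and 2.7, it vanishes whenever all these covectors are among the six Pauli eigen-covectors. So it vanishes identically.

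For an $s$-element set $S\subseteq R'$, consider the following condition on $(\theta,t)$:
$$\text{no }\psi\ne0\text{ satisfies }\beta(\partial_T\varphi_\theta(t),\psi)=0\text{ for all }T\subseteq S.\tag{4}$$
It is Zariski open in the covectors outside $S$. We show that it can hold. By Lemma 2.2(a), we can measure the other qubits so that $\rho(S)=s$. The derivatives then span $2^s$ basis vectors of one matching. At most $m^2<2^s$ basis vectors are within distance two of a given one, so Lemma 2.7 gives (4).

Hence there is a $t$ at which (4) holds for all $S$ and all $\theta$ in a dense open set. For such $\theta$, we claim that the derivatives of order at most $s$ at $t$ determine $\varphi_\theta$ within the family.

Suppose that $\varphi_{\theta'}\ne\varphi_\theta$ has the same derivatives. Take a minimal $T$ with $\psi=\partial_T(\varphi_{\theta'}-\varphi_\theta)(t)\ne0$. Then $|T|>s$. Move only the coordinates in $T$, by $h$. The difference of the two polynomials becomes $h^T\psi$, where $h^T=\prod_{v\in T}h_v$. Since both satisfy the quadratic equation,
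$$2\beta(\varphi_\theta(t+h),\psi)+h^T\beta(\psi,\psi)=0.$$
Comparing coefficients contradicts (4) for any $s$-element $S\subset T$. The derivatives of order at most $s$ have at most $2^m(q+1)^s$ coordinates, which proves the bound. ∎

*Proof of Theorem 1.2.* Let $\lambda$ be the cut-rank of $D\cup U$ in $G^+$. It is bounded, so there is a bounded $q$ with $2^{\lambda+m}(q+1)^s<2^q$.

Choose a maximal set $R'\subseteq R\setminus D$ whose subsets of size at most $s$ are independent in $L^*$. Suppose that it has at least $q$ elements, and keep $q$ of them. By Section 2.4, each output of $G$ on these qubits is a sum of $2^\lambda$ outputs of $G^+-D-U$, up to scalars and fixed single-qubit operators. By Lemma 4.11, such sums are not dense. This contradicts universality.

So $|R'|<q$. By maximality and submodularity, $R\setminus D$ is covered by at most $(q+1)^s$ sets with $\rho<s$ in $L^*$, one for each subset of $R'$ of size less than $s$. Each contains at most $b$ nodes, by Lemma 4.9. Their union with $D$ contains $R$, has bounded cut-rank in $G$, and contains boundedly many nodes of $A$. Its complement violates (2) when $A$ is large enough. ∎

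## 5 Simulation Algorithm and Running Time

We first evaluate the multilinear polynomial
$$\Phi_G(t)=\sum_{S\subseteq V(G)}(-1)^{e(S)}\prod_{v\in S}t_v .$$
Take $c$ from Theorem 1.2 and put $p=c+2^c$. The *table* of $G$ at $t$ lists the values $\partial_S\Phi_G(t)$ for $|S|\le p$.

### 5.1 Extending the Table

Let $Q$ be an ordered set of $p$ vertices. For $S\subseteq Q$, let $x_S(t)$ be $\partial_S\Phi_G$ with the coordinates in $Q$ set to zero. By multilinearity,
$$x_S(t)=\sum_{S\subseteq T\subseteq Q}\partial_T\Phi_G(t)\prod_{u\in T\setminus S}(-t_u).\tag{5}$$

**Lemma 5.1.** *There is a nonzero integer polynomial $f$, depending only on $H$, with $f(x(t))\equiv0$ for all $H$-free $G$ and all $Q$.*

*Proof.* Let $R$ consist of the first $c$ members of $Q$. Let $f$ be the determinant of the matrix $(x_{S\cup\{w\}})$, where $S\subseteq R$ and $w\in Q\setminus R$. Its entries are distinct variables, so $f\ne0$. The value $f(x(t))$ is a maximal minor of the Jacobian of a polynomial map whose values are outputs on $R$. If it were nonzero, $R$ would be universal. ∎

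**Lemma 5.2.** *Let $G$ be $H$-free and $v\notin Q$. Then $\partial_{Q\cup\{v\}}\Phi_G(t)$ can be computed from the table at $t$ with $O_H(1)$ arithmetic operations, provided that $t$ avoids the zeros of a certain nonzero polynomial of degree $O_H(n)$.*

*Proof.* Among the nonzero iterated partial derivatives $g$ of $f$ with $g(x(t))\equiv0$, take one of highest order. Write $g_S=\partial g/\partial x_S$. Since $g$ is not constant, some $g_S(x(t))$ is not identically zero. Differentiating in $t_v$ gives
$$\sum_{S\subseteq Q}g_S(x(t))\,\partial_vx_S(t)=0.$$
By (5), this is a linear equation in the values $\partial_{T\cup\{v\}}\Phi_G(t)$, for $T\subseteq Q$. All of them are in the table except the one we want, whose coefficient is
$$\sum_{S\subseteq Q}g_S(x(t))\prod_{u\in Q\setminus S}(-t_u).$$
This polynomial is nonzero, because $x(t)$ does not depend on the coordinates in $Q$.

Exclude the zeros of this coefficient for each possible choice of $g$. Also exclude the zeros of $g'(x(t))$ for each derivative $g'$ of $f$ for which it is not identically zero. Then we find $g$ by evaluating the derivatives of $f$ at $x(t)$, and solve the equation. ∎

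### 5.2 Vertex Insertion

Let $G_i$ be induced on the first $i$ vertices. Then
$$\Phi_{G_i}(t)=\Phi_{G_{i-1}}(t)+t_i\,\Phi_{G_{i-1}}(t'),\tag{6}$$
where $t'$ is obtained by negating the coordinates of the neighbours of $i$.

> **Algorithm 1:** Evaluation at a random point
>
> **Input:** An $H$-free graph $G$ on $\{1,\dots,n\}$, with $n>p$, and a point $t$.
>
> **Output:** $\Phi_G(t)$.
>
> 1. Compute the table of $G_p$ directly.
> 2. For $i=p+1,\dots,n$:
>    - Copy the table of $G_{i-1}$.
>    - For each neighbour $v<i$ of $i$, negate $t_v$ in the copy. To do so, subtract $2t_v\,\partial_{S\cup\{v\}}\Phi$ from each entry $\partial_S\Phi$ with $v\notin S$, first computing the missing derivatives by Lemma 5.2.
>    - Combine the two tables by (6) to obtain the table of $G_i$.
> 3. Return the entry for $S=\emptyset$.

### 5.3 The Running Time

*Proof of Theorem 1.1.* Algorithm 1 uses Lemma 5.2 at most $n^{p+2}$ times, always at a point obtained from $t$ by prescribed sign changes. It is therefore correct outside the zeros of one nonzero polynomial of degree $O_H(n^{p+3})$. In a correct run, all numbers have polynomial length. We abort a run that exceeds this length or divides by zero.

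To evaluate $\Phi_G$ at an arbitrary point $\zeta$, choose $\eta$ uniformly from $\{1,\dots,M\}^n$. Run the algorithm at $\zeta+j\eta$ for $j=1,\dots,n+1$, and interpolate to $j=0$. By the Schwartz–Zippel lemma, the failure probability is $O_H(n^{p+4}/M)$.

The inner product with a product vector is such a value times a known scalar. A vertex whose covector is a multiple of $\langle1|$ is first deleted, and the signs at its neighbours are changed. This proves the first part.

For the second part we follow [4]. Start with a uniformly random $x\in\{0,1\}^n$, which is the distribution of $|G\rangle$ in the standard basis. When the computation selects a qubit $v$ and a basis, change the basis at $v$. Then resample $x_v$ in proportion to the two squared absolute amplitudes, keeping the other coordinates fixed, and report $x_v$.

A change of basis at $v$ does not alter the joint distribution of the other coordinates, given the earlier results. By induction, $x$ always has the correct distribution in the current bases. The procedure needs $2n$ amplitudes, and we compute each with failure probability at most $\varepsilon/4n$. Rounding the random choices adds at most $\varepsilon/2$. ∎

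## 6 Concluding Remarks

Theorem 1.1 gives a dichotomy for every class of graphs. Either every graph is a vertex-minor of a member of the class, or measurement-based computation on the class has an efficient classical simulation. In the first case, the theorem does not say how large those members must be.

The exponent of the running time depends on $H$, and the proof gives no explicit bound for it. It would be interesting to know whether the exponent can be made independent of $H$, and whether amplitudes can be computed deterministically.

The algorithm uses only multilinearity, the recurrence (6), and one polynomial identity. Weighted counts of cliques and of independent sets satisfy similar recurrences. It is natural to ask on which hereditary classes they also satisfy an identity.
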